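\documentclass{amsart}
\usepackage[a4paper,hmargin=3cm,vmargin=3.5cm]{geometry}
\usepackage{amssymb}

\let\geq=\geqslant
\let\leq=\leqslant
\let\ptl=\partial
\let\Sg=\Sigma
\let\eps=\varepsilon
\newcommand{\rr}{\mathbb{R}}
\newcommand{\rrn}{\mathbb{R}^{n+1}}
\newcommand{\escpr}[1]{\langle #1\rangle}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Singular isoperimetric regions for log-concave densities]{On the singularities of isoperimetric regions in Euclidean space with log-concave density}
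\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Manifolds with density, isoperimetric problem, log-concave density, singular set, Simons cone}
\subjclass[2020]{49Q20, 53A10}

\begin{abstract}
We study the regularity of isoperimetric regions in $\rrn$ with a smooth log-concave density. Their boundaries are smooth off a closed set of dimension at most $n-7$, and it has been conjectured that log-concavity excludes singularities altogether. We prove that the bound $n-7$ is optimal for every $n\geq 8$, and that the singular set can consist of two diffeomorphic copies of any compact subset of $\rr^{n-7}$. Our densities are even, uniformly log-concave and Gaussian outside a compact set, and the minimizers are unique up to complement.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{isoperimetric problem} for a density $f=e^{-V}$ on $\rrn$ asks for the sets of least weighted perimeter among those of a given weighted volume. For a set $F$ of locally finite perimeter, with reduced boundary $\ptl^*F$, these quantities are
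\[
\vol(F)=\int_F f\,dv,\qquad P(F)=\int_{\ptl^*F}f\,da.
\]
A solution is called an \emph{isoperimetric region}, or a \emph{minimizer}. The density is \emph{log-concave} if $V$ is convex, and \emph{uniformly log-concave} if $\nabla^2V\geq c\,\mathrm{Id}$ for some $c>0$. Such densities are the weighted counterpart of convex domains.

For the Gaussian density, C.~Borell \cite{borell} and V.~N.~Sudakov and B.~S.~Tirel'son \cite{st} showed that half-spaces are minimizers. C.~Rosales, A.~Ca\~nete, V.~Bayle and F.~Morgan \cite{rcbm} studied general densities by variational methods. Their conjecture on radial log-convex densities was later proved by G.~Chambers \cite{chambers}. For strictly log-concave densities they showed that smooth stable regions have connected boundary and that, on the line, minimizers are half-lines. They also found a planar example whose minimizers are neither disks nor half-planes, and proposed a closer study of the shapes that log-concavity allows.

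The first question about these shapes is whether they are smooth. For any smooth density, the boundary of a minimizer is a smooth hypersurface off a closed \emph{singular set} of Hausdorff dimension at most $n-7$, see \cite[3.10]{morgan} and \cite[Theorem 2.8]{rcbm}. P.~Sternberg and K.~Zumbrun \cite{sz1,sz2} conjectured that in a convex domain the singular set is empty in every dimension. They showed that the Simons cone is unstable in the ball, but is a local minimizer in some nearby nonconvex domains. D.~Jerison \cite[Conjecture 2.4]{jerison} extended the conjecture to densities: if $V$ is strictly convex and has suitable growth, then isoperimetric boundaries should be Lipschitz graphs, and hence smooth. Singular minimizers were first constructed by G.~Niu \cite{niu}, and in greater variety by K.~Marshall-Stevens and Niu \cite{mn1,mn2}. These examples lie in Riemannian manifolds built for the purpose, with no convexity or curvature condition imposed.

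In this paper we show that log-concavity does not improve the general regularity theorem in any dimension $n\geq8$. Write the points of $\rrn$ as $(X,t)$ with $X\in\rr^n$, and let $z$ be the first coordinate of $X$. Fix $\sigma>1$ and put
\[
V_0(X,t)=\tfrac12t^2+q(X),\qquad q(X)=\tfrac12\big(|X|^2-(1-\sigma^{-2})z^2\big).
\]
Our main result is Theorem~\ref{th:main}: \emph{for every $n\geq8$ and every compact $S\subset\rr^{n-7}$, there is a smooth, even, uniformly log-concave density, equal to $e^{-V_0}$ outside a compact set, whose minimizer of half the total volume is unique up to complement and has as singular set two antipodal diffeomorphic copies of $S$}. Thus the conjecture for densities already fails in $\rr^9$, where the singular set can be a pair of points, a pair of segments or a Cantor set. We do not decide the case of $\rr^8$, and our method does not apply to convex domains with constant density.

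The idea is to place the singularities in the tail of the Gaussian. There the term $t^2/2$ acts as a strong drift, and the slices $\{t=\text{const}\}$ of a stationary hypersurface move almost by mean curvature flow, forced by $\nabla_XV$. Any smooth forcing comes from a convex potential, provided we let the slices expand fast enough. The same drift prevents a competitor from gaining anything in the tail. The link with mean curvature flow is that of T.~Ilmanen's elliptic regularization \cite{ilmanen}. The use of a convex potential to steer a parabolic equation in a region of small mass is inspired by J.~de Dios Pont's counterexample to the hot spots conjecture \cite{dedios}.

In Section~\ref{sec:necks} we give an explicit strict subcalibration for the smooth minimal ``necks'' which approximate the Simons cone in $\rr^8$, in the spirit of A.~Davini \cite{davini} and G.~De Philippis and E.~Paolini \cite{dpp}. In Section~\ref{sec:closing} we let the width of the necks vanish exactly on $S$. This device is due to L.~Simon \cite{simon}, who used it to produce stable minimal hypersurfaces with prescribed singular set by perturbing the metric. In Section~\ref{sec:density} we construct the density. In Section~\ref{sec:main} we prove global minimality, using a calibration in the tail and the quantitative Gaussian isoperimetric inequality of M.~Barchiesi, A.~Brancolini and V.~Julin \cite{bbj} in the bulk.

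We write $\divv_VY=\divv Y-\escpr{\nabla V,Y}$, so that the generalized mean curvature of a hypersurface with unit normal $N$ is $H_V=\divv_VN$. We fix smooth cutoffs $\chi,\chi_1:[0,\infty)\to[0,1]$ such that $\chi=1$ on $[0,1]$, $\chi=0$ on $[3/2,\infty)$, $\chi_1=1$ on $[1/2,2]$, and $\chi_1$ is supported in $(1/4,3)$. The letters $c,C$ denote positive constants which may change from line to line.

\section{Necks for the Simons cone}
\label{sec:necks}

Let $x,y\in\rr^4$ and $\hat y=y/|y|$. The Simons cone is $\mathcal C=\{|y|=|x|\}$. A hypersurface $\{|y|=u(x)\}$ is minimal if and only if
\[
\cM(u):=\frac3u-\Delta u+\frac{\nabla^2u(\nabla u,\nabla u)}{1+|\nabla u|^2}=0 .
\]
Let $\varphi(r)$, $r=|x|$, be the smooth radial solution with $\varphi(0)=1$, see \cite{bdg,hs}. It satisfies $\varphi''/(1+\varphi'^2)+3\varphi'/r=3/\varphi$. We put
\[
p=\varphi',\qquad b=\varphi\varphi'/r,\qquad h=\varphi-r\varphi'.
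\]

\begin{lemma}
\label{lem:profile}
The function $\varphi$ is defined for all $r\geq0$, and
\[
0\leq p<1,\qquad (2+p^2)/3<b<1,\qquad h>0.
\]
For large $r$, both $\varphi-r$ and $h$ are convergent power series in $1/r$. Moreover $\varphi-r=O(r^{-2})$, and $h$ is comparable to $r^{-m}$ for some $m\in\{2,3\}$.
\end{lemma}

\begin{proof}
With a dot for $r\,d/dr$, we have
\[
\dot p=3p(1+p^2)\frac{1-b}{b},\qquad \dot b=3(1+p^2)(1-b)+p^2-b,
\]
and $(p,b)=(0,3/4)$ at $r=0$. Suppose $0<p<1$. On the line $b=1$ we have $\dot b=p^2-1<0$. On the curve $b=(2+p^2)/3$ we have
\[
\dot b-\tfrac23p\dot p=\frac{(1-p^2)^2(p^2+2/3)}{2+p^2}>0.
\]
So the orbit stays between these two curves, $p$ increases, and $(p,b)$ tends to the equilibrium $(1,1)$. The linearization there has eigenvalues $-3,-4$, with eigenvectors $(2,1)$ and $(3,2)$. There are no resonances, so by Poincar\'e's linearization theorem $(p,b)$ is an analytic function of $(r^{-3},r^{-4})$ for large $r$. Finally $\varphi=rb/p$ and $h=r(b-p^2)/p$, and the differential of $b-p^2$ vanishes on neither eigenvector.
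\end{proof}

For $\eps>0$ let $\varphi_\eps(x)=\eps\varphi(|x|/\eps)$, and let $\varphi_0(x)=|x|$. Then $\cM(\varphi_\eps)=0$ and $\max(\eps,|x|)\leq\varphi_\eps\leq\eps+|x|$. We call $\{|y|=\varphi_\eps\}$ the \emph{neck of width $\eps$}. Let $Z_\eps$ be the normalized gradient of $|y|^{7/2}-\varphi_\eps^{7/2}$, that is,
\[
Z_\eps=\frac{\hat y-k^{5/2}\nabla\varphi_\eps}{(1+k^5|\nabla\varphi_\eps|^2)^{1/2}},\qquad k=\frac{\varphi_\eps(x)}{|y|}.
\]
It is locally Lipschitz in $(x,y,\eps)$ where $(x,y)\neq0$. Put $\varrho=(|x|^2+|y|^2+\eps^2)^{1/2}$.

\begin{lemma}
\label{lem:subcal}
There are $c>0$ and $\kappa\in(0,1/4)$, independent of $\eps\geq0$, such that
\[
\frac{\ptl}{\ptl|y|}\divv Z_\eps\geq\frac c{\varrho^2}\ \text{ if }|k-1|\leq\kappa,\qquad
\sgn(1-k)\divv Z_\eps\geq\frac c\varrho\ \text{ if }|k-1|\geq\kappa.
\]
\end{lemma}

\begin{proof}
Evaluate $p$ and $b$ at $|x|/\eps$, with $p=b=1$ if $\eps=0$, and put $\vartheta=p^2k^5$. Using $\varphi\varphi''=3(1+p^2)(1-b)$ we compute
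\[
\divv Z_\eps=\frac{k^{5/2}g(k)}{\varphi_\eps(1+\vartheta)^{3/2}},\qquad
g(k)=3(k^{-3/2}-1)+\tfrac{11}2p^2(k^{7/2}-1)-3bp^2(k^5-1).
\]
Lemma~\ref{lem:profile} and the weighted inequality of the means give
\[
15b\geq5(2+p^2)\geq5\,(20/7)^{7/10}(10/3)^{3/10}p^{3/5}\geq14.9\,p^{3/5}.
\]
Also $\vartheta\leq\frac3{13}+\frac{10}{13}\vartheta^{13/10}$ by Young's inequality. Therefore
\[
k^{5/2}g'(k)=-\tfrac92+\tfrac{77}4\vartheta-15bp^2k^{13/2}\leq-\tfrac1{20}\big(1+\vartheta^{13/10}\big).
\]
Since $g(1)=0$ and $(p,b)$ lies in a compact set, the claims follow for $1/2\leq k\leq2$. For $k\leq1/2$ we get $g\geq ck^{-3/2}$, so that $\divv Z_\eps\geq c/|y|$. For $k\geq2$ we get $-g\geq c(1+p^{13/5}k^5)$. Treating $\vartheta\leq1$ and $\vartheta\geq1$ separately, we obtain $-\divv Z_\eps\geq c/\varphi_\eps$.
\end{proof}

\section{Closing the necks over a compact set}
\label{sec:closing}

In this section the width of the neck depends on a parameter
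\[
\omega=(w,s)\in O=\{w\in\rr^{n-8}:|w|<2\}\times(1/3,2/3).
\]
We solve perturbations of the equation $\cM(u)=0$ to infinite order at the points where the neck closes.

Embed $\rr^{n-7}$ diffeomorphically onto a small ball in $O$, and let $\hat S$ be the image of the given compact set $S$. Choose a smooth $\phi:O\to[0,1]$ which vanishes exactly on $\hat S$ and equals $1$ outside a compact subset of $O$. Put $\eps(\omega)=\exp(1-1/\phi(\omega))$. Then $\eps$ is smooth, vanishes exactly on $\hat S$, and
\begin{equation}
\label{eq:flat}
|\ptl^\beta\eps|\leq C_{\beta,\eta}\,\eps^{1-\eta}\qquad\text{for all }\beta\text{ and all }\eta\in(0,1).
\end{equation}

Let $\rho=(|x|^2+\eps^2)^{1/2}$. We denote by $\cS^j$ the Fr\'echet space of functions $g(x,\omega)$ on $\{|x|<1\}\times O$ which vanish on $\{\eps=0\}$, are smooth on $\{\eps>0\}$, and satisfy there
\[
|\ptl_x^\alpha\ptl_\omega^\beta g|\leq C_{\alpha,\beta,\eta}\,\eps^{3-\eta}\rho^{j-|\alpha|}\qquad\text{for all }\alpha,\beta\text{ and all }\eta\in(0,1).
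\]
These functions are smooth on $\{\rho>0\}$. Since $\eps\leq\rho\leq2$, we have
\begin{equation}
\label{eq:algebra}
\cS^j\subset\cS^{j-1},\qquad\ptl_x\cS^j\subset\cS^{j-1},\qquad\cS^i\cdot\cS^j\subset\cS^{i+j+3}.
\end{equation}
Let $B,B'$ stand for any of the operators $\ptl_{\omega_i}$ and $1-x\cdot\nabla_x$. They preserve $\cS^j$. Moreover $B\varphi_\eps$ equals $(\ptl_{\omega_i}\eps)\,h(|x|/\eps)$ or $\eps\,h(|x|/\eps)$, so that $B\varphi_\eps\in\cS^{-2}$ by Lemma~\ref{lem:profile} and \eqref{eq:flat}.

We say that $u$ is \emph{admissible} if it is radial in $x$, $u-\varphi_\eps\in\cS^0$, and $|u-\varphi_\eps|\leq\varphi_\eps/2$. We consider operators $\cE_\delta$, $\delta\in[0,1]$, which commute with the rotations of $x$ and have the form
\begin{equation}
\label{eq:type}
\cE_\delta(u)=\cM(u)+\sum_iA_i(x,\omega,u,\nabla_{x,\omega}u,\delta)\,Q_i(u).
\end{equation}
Here $\cM$ acts in $x$, the sum is finite, the $A_i$ are smooth up to the boundary, and each $Q_i(u)$ is one of
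\[
Bu,\qquad BB'u,\qquad Bu\;\ptl_xB'u,\qquad Bu\;B'u\;\ptl_x^2u.
\]
Let $-\cL$ be the linearization of $\cM$ at $\varphi_\eps$.

\begin{lemma}
\label{lem:linear}
Let $j\geq-2$.
\begin{itemize}
\item[(i)] On functions radial in $x$, the operator $\cL$ has a continuous right inverse $\cG:\cS^j\to\cS^{j+2}$.
\item[(ii)] If $u$ is admissible, then $\cE_\delta(u)\in\cS^{-2}$. If $v\in\cS^{j+2}$ and $u+v$ is also admissible, then
\[
\cE_\delta(u+v)-\cE_\delta(u)+\cL v\in\cS^{j+2}.
\]
Each seminorm of this remainder is at most a constant times a seminorm of $v$, uniformly for $\delta\in[0,1]$ and for $u-\varphi_\eps$, $v$ in bounded subsets of $\cS^0$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Suppose first that $\eps=1$, and put $\Lambda=r^3\varphi^3(1+p^2)^{-3/2}$. For radial $v$,
\[
(1+p^2)\,\cL v=\Lambda^{-1}(\Lambda v')'+3(1+p^2)\varphi^{-2}v,
\]
and $\cL h=0$ by dilation invariance. Hence
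\[
v(r)=h(r)\int_0^r\frac1{\Lambda h^2}\Big(\int_0^{r'}\Lambda h\,(1+p^2)\,g\Big)dr'
\]
solves $\cL v=g$. By Lemma~\ref{lem:profile}, if $|g|\leq(1+r)^j$ on $[0,R]$, then $|v|\leq C(1+r)^{j+2}$ there, with $C$ independent of $R$. The corresponding bounds for derivatives follow from the formula for $r\geq1/2$, and from interior elliptic estimates near $r=0$. For general $\eps>0$, apply this to $\eps^2g(\eps x',\omega)$ and set $x=\eps x'$. Differentiating in $\omega$ at fixed $x'$ amounts to applying $\ptl_\omega+(\ptl_\omega\log\eps)\,x\cdot\nabla_x$, which preserves every $\cS^i$ by \eqref{eq:flat}.

(ii) For admissible $u$, the functions $A_i(x,\omega,u,\nabla u,\delta)$, $\rho/u$ and $\rho\,\ptl_x^2u$ have $\ptl_x^\alpha\ptl_\omega^\beta$-derivatives bounded by $C\eps^{-\eta}\rho^{-|\alpha|}$. So multiplication by them preserves each $\cS^i$. By \eqref{eq:algebra} we have $Q_i(u)\in\cS^{-2}$, and in particular $\cE_\delta(\varphi_\eps)\in\cS^{-2}$.

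Now integrate the linearization of $\cE_\delta$ along the segment from $u$ to $u+v$. The linearization of $\cM$ at an admissible function differs from $-\cL$ by an operator whose coefficients of order $2,1,0$ lie in $\cS^{-1},\cS^{-2},\cS^{-3}$. By \eqref{eq:algebra} this operator maps $v$ into $\cS^{j+2}$. The variation of each $Q_i$ lies in $\cS^{j+2}$ by the same rules. The variation of $A_i$ lies in $\cS^{j+1}$ and is multiplied by $Q_i\in\cS^{-2}$, so the product lies in $\cS^{j+2}$. All these bounds are linear in $v$. Taking $j=-2$ and starting from $\varphi_\eps$, we get $\cE_\delta(u)\in\cS^{-2}$.
\end{proof}

\begin{proposition}
\label{prop:formal}
There are admissible functions $u^\delta$, for small $\delta\geq0$, which equal $\varphi_\eps$ where $|x|\geq1/2$ or $\eps\geq1/2$, and such that:
\begin{itemize}
\item[(i)] $u^0$ depends only on $\cE_0$, and $\cE_0(u^0)\in\cS^0$.
\item[(ii)] If $\delta>0$, then $\cE_\delta(u^\delta)\in\cS^j$ for every $j$.
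\item[(iii)] As $\delta\to0$, we have $u^\delta-u^0\to0$ and $\cE_\delta(u^\delta)\to\cE_0(u^0)$ in $\cS^0$.
\end{itemize}
\end{proposition}

\begin{proof}
For $0<\lambda\leq1/4$ put $\cG_\lambda=\chi(4|x|)\chi(\eps/\lambda)\,\cG$, and let $g\in\cS^j$ be radial. The function $\cL\cG_\lambda g-g$ is supported in $\{\rho\geq\lambda\}$, so it lies in every $\cS^i$ and depends continuously on $g$. Also $\cG_\lambda g\to0$ in $\cS^{j+2}$ as $\lambda\to0$. Indeed, the cutoffs are uniformly bounded multipliers by \eqref{eq:flat}, and $\eps^{3-\eta/2}\leq C\lambda^{\eta/2}\eps^{3-\eta}$ on their support.

Take $u^0=\varphi_\eps+\cG_\lambda\cE_0(\varphi_\eps)$, with $\lambda$ so small that $|u^0-\varphi_\eps|\leq\varphi_\eps/4$. Lemma~\ref{lem:linear} gives (i). The difference $g_\delta=\cE_\delta(u^0)-\cE_0(u^0)$ is $O(\delta)$ in $\cS^{-2}$. Hence $u_0=u^0+\cG_{1/4}\,g_\delta$ satisfies
\[
u_0-u^0=O(\delta),\qquad\cE_\delta(u_0)-\cE_0(u^0)=O(\delta)\qquad\text{in }\cS^0.
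\]
Fix a small $\delta>0$. Given $u_j$ with $\cE_\delta(u_j)\in\cS^{2j}$, put $u_{j+1}=u_j+\cG_{\lambda_j}\cE_\delta(u_j)$. Choose $\lambda_j$ so that the increment is within distance $2^{-j}\delta$ of $0$ in each of $\cS^2,\dots,\cS^{2j+2}$, for fixed invariant metrics. Then $\cE_\delta(u_{j+1})\in\cS^{2j+2}$ by Lemma~\ref{lem:linear}. The limit $u^\delta$ of the $u_j$ satisfies $u^\delta-u_j\in\cS^{2j+2}$ for all $j$, which gives (ii). Finally $u^\delta-u_0\to0$ in $\cS^2$ as $\delta\to0$, which gives (iii).
\end{proof}

\section{Construction of the density}
\label{sec:density}

We first build a family of hypersurfaces in $\rr^n$ which starts and ends at a hyperplane and contains the necks. Write $\xi=(x,y,w)\in\rr^4\times\rr^4\times\rr^{n-8}$, and let $\mathcal B=\{|x|\leq2,\,|y|\leq12,\,|w|\leq2\}$.

\begin{lemma}
\label{lem:isotopy}
There is a Lipschitz function $G_*(\xi,s)$ on $\rr^n\times\rr$ such that:
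\begin{itemize}
\item[(i)] $G_*=x_1$ outside a compact subset of $\rr^n\times(0,1)$.
\item[(ii)] $G_*$ is smooth near its zero set, and $\nabla_\xi G_*\neq0$ there.
\item[(iii)] $G_*=|y|-\varphi_1(x)$ on $\mathcal B\times[1/3,2/3]$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $h>0$, the domain $\{|y|\leq\varphi_1(x)\}\subset\rr^n$ is strictly star-shaped about the origin. So it agrees, in the ball $D$ of radius $20$, with a smooth, compact, strictly star-shaped domain $\Omega$ whose boundary has a point outside $\overline D$. Map $\Omega$ to a round ball by a diffeomorphism of $\rr^n$, invert at the image of that point, and apply an isometry. We obtain an orientation-preserving embedding $\Theta$ of $\overline D$ such that $x_1\circ\Theta$ is a defining function for $\ptl\Omega$, negative inside $\Omega$.

By the disk theorem \cite[Chapter 8, Theorem 3.1]{hirsch}, $\Theta$ extends to a diffeomorphism of $\rr^n$ which is joined to the identity by a compactly supported isotopy. Choose such an isotopy $\Theta_s$, equal to $\Theta$ for $s\in[1/4,3/4]$ and to the identity for $s\notin(1/8,7/8)$. Then interpolate between $x_1\circ\Theta_s$ and $|y|-\varphi_1$ by a cutoff supported in $D\times(1/4,3/4)$.
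\end{proof}

Let $u$ be admissible and equal to $\varphi_\eps$ where $|x|\geq1/2$ or $\eps\geq1/2$. Extend it to $|x|\geq1$ as $\chi(|x|)\varphi_\eps+(1-\chi(|x|))\varphi_1$. Define
\[
G=G_*+\chi(|y|/7)\,(\varphi_1-u)\ \text{ on }\mathcal B\times[1/3,2/3],\qquad G=G_*\ \text{ elsewhere}.
\]
In this box $G$ has the sign of $|y|-u$, and equals $|y|-u$ for $|y|\leq7$. For $0<r\leq1/4$ let $\cN_r=\{\omega\in O,\ \varrho<r\}$. The sets $\cN_r$ shrink to $\{x=y=0\}\times\hat S$ as $r\to0$. Outside any $\cN_r$, the function $G$ is smooth near its zero set and $\nabla_\xi G\neq0$ there. Fix a cutoff $\zeta\in C_0^\infty(\rr^n\times(0,1))$ equal to $1$ on a neighborhood of the compact set in Lemma~\ref{lem:isotopy}\,(i).

Next we transplant this picture to the tail of the Gaussian. Let $M\geq1$ be a constant, to be chosen below. Take a smooth positive function $a(s)$, constant on $(-\infty,-1]$ and on $[2,\infty)$, with $a^2\geq2\sigma^2M$ everywhere and $a'=Ma$ on $[0,1]$. For $L\geq1$ we use $(\xi,s)$ as coordinates on $\{t>0\}$ through
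\[
X=a(s)\,\xi,\qquad t=L\exp\int_{-1}^sa^2,
\]
and we put $\delta=L^{-2}$. Unless a subscript indicates otherwise, $\nabla$ and $\divv$ now refer to the Euclidean coordinates $(X,t)$. We have
\begin{equation}
\label{eq:coords}
\nabla_X=a^{-1}\nabla_\xi,\qquad t\,\ptl_t=a^{-2}\big(\ptl_s-(a'/a)\,\xi\cdot\nabla_\xi\big).
\end{equation}

Let $U$ be a regularized maximum of $q(X)$ and $M|\xi|^2/2+A(s)$, equal to the true maximum where they differ by at least $1$. We take $A$ smooth, equal to $-2$ outside a compact subset of $(-1,2)$, and so large on $[0,1]$ that $U=M|\xi|^2/2+A(s)$ near the support of $\zeta$. Since $M|\xi|^2/2\leq q/2$, we have $U=q$ outside a compact subset of $\rr^n\times(-1,2)$. Moreover $U$ is smooth, even in $z$, uniformly convex in $X$, and independent of $L$ as a function of $(\xi,s)$. Put $V_1=t^2/2+U$.

Near the regular part of $\Sg=\{G=0\}$ define
\[
e=\divv_{V_1}\big(\nabla G/|\nabla G|\big).
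\]
On $\Sg$ this is the generalized mean curvature for $V_1$. It vanishes on $\Sg\cap\{\zeta<1\}$, where $\Sg$ is the hyperplane $\{z=0\}$. On the support of $\zeta$, the terms containing $M$ cancel to leading order, and \eqref{eq:coords} gives
\begin{equation}
\label{eq:limit}
a|\nabla G|=|\nabla_\xi G|+O(\delta),\qquad
a\,e=\divv_\xi\frac{\nabla_\xi G}{|\nabla_\xi G|}-\frac{\ptl_sG}{|\nabla_\xi G|}+O(\delta).
\end{equation}
Both expressions are smooth in $\delta$ down to $\delta=0$.

In the box, $\Sg$ is the graph of $\tilde u(ax,aw,t)=a\,u(x,w,s)$. The derivatives of $\tilde u$ in the first two variables are $\nabla_xu$ and $\nabla_wu$, and
\[
t\,\ptl_t\tilde u=a^{-1}Du,\qquad Du:=\ptl_su+M(u-x\cdot\nabla_xu-w\cdot\nabla_wu).
\]
Hence the quantity $a(1+|\nabla\tilde u|^2)^{1/2}e$, evaluated on $\Sg$, equals
\[
\cE_\delta(u):=a\Big(\frac3{\tilde u}-\Delta\tilde u+\frac{\nabla^2\tilde u(\nabla\tilde u,\nabla\tilde u)}{1+|\nabla\tilde u|^2}\Big)+\ptl_su+\frac{A'-M^2(|x|^2+u^2+|w|^2)}{a^2t^2}\,Du.
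\]
Since $Du$ is a combination of the $Bu$, this operator has the form \eqref{eq:type}. For $\delta=0$ it reduces to
\[
\cE_0(u)=\ptl_su+\frac3u-\Delta_{x,w}u+\frac{\nabla^2_{x,w}u(\nabla_{x,w}u,\nabla_{x,w}u)}{1+|\nabla_{x,w}u|^2},
\]
which does not involve $M$, $a$ or $A$. From now on $u=u^\delta$ is the function given by Proposition~\ref{prop:formal}.

We remove the error $e$ by changing the potential. Define
\begin{gather*}
W'=\chi_1\Big(\frac{|y|}{\varphi_\eps}\Big)\frac{(|y|-u)\,\cE_\delta(u)}{1+|\nabla\tilde u|^2},\qquad
W''=\chi\Big(\frac{|G|}{g_0}\Big)\frac{G\,e}{|\nabla G|},\\
W_\delta=\zeta\,\big(\chi(8\varrho)\,W'+(1-\chi(8\varrho))\,W''\big).
\end{gather*}
Here $\chi(8\varrho)$ is extended by zero, and $g_0$ is a constant, depending only on $u^0$, so small that $W''$ is smooth outside $\cN_{1/10}$. Put $V=V_1+W_\delta$ and $E=\{G<0\}$ in $\{t>0\}$. For $t\leq L$ we have $V=V_0$ and $E=\{z<0\}$. We extend both to $\rrn$ by requiring that $V$ be even and that $-E$ be the complement of $\overline E$. We keep the notation $\Sg$ for $\ptl E$, and write $N$ for its outer unit normal.

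\begin{proposition}
\label{prop:density}
We can choose $M$ so that, for all large $L$:
\begin{itemize}
\item[(i)] $V$ is smooth and $\nabla^2V\geq c\,\mathrm{Id}$. In the coordinates $(\xi,s)$, the function $V-V_0$ is supported in a fixed compact subset of $\rr^n\times(-1,2)$, and is bounded in $C^2$ independently of $L$.
\item[(ii)] The singular set of $\Sg\cap\{t>0\}$ is $\{x=y=0\}\times\hat S$. At each of its points the tangent cone is $\mathcal C\times\rr^{n-7}$.
\item[(iii)] $H_V=0$ on the regular part of $\Sg$.
\end{itemize}
\end{proposition}

\begin{proof}
On the support of $W'$, the quantities $|y|$ and $\rho$ are comparable. So if $\cE_\delta(u)\in\cS^j$, the derivatives of $W'$ of order $m$ in $(\xi,s)$ are $O(\eps^{3-\eta}\rho^{j+1-m})$. For $m\leq j+2$ they tend to zero with $\eps$, and $W'$ is of class $C^{j+2}$. By Proposition~\ref{prop:formal}, it follows that $W_0\in C^2$, that $W_\delta\in C^\infty$ for $\delta>0$, and that $W_\delta\to W_0$ in $C^2$ as $\delta\to0$.

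By \eqref{eq:limit} and Proposition~\ref{prop:formal}\,(i), the function $W_0(\xi,s)$ does not depend on $M$. We may therefore choose
\[
M=1+2\sup\|\nabla_\xi^2W_0\|.
\]
On the support of $\zeta$ we then have $\nabla_\xi^2(U+W_\delta)=M\,\mathrm{Id}+\nabla_\xi^2W_\delta\geq(M/4)\,\mathrm{Id}$ for small $\delta$. Thus $\nabla_X^2V\geq c\,\mathrm{Id}$ everywhere, with $c$ independent of $L$. By \eqref{eq:coords}, $\ptl_t\nabla_XV=O(L^{-1})$ and $\ptl_t^2V=1+O(L^{-2})$. This proves (i).

The function $u$ is smooth and positive where $\rho>0$. Also $|u-|x||\leq C\eps$, and $\eps$ vanishes to infinite order on $\hat S$. This proves (ii). Finally, $W'$ and $W''$ vanish on $\Sg$ and have normal derivative $e$ there. Hence $\ptl_NW_\delta=\zeta e=e$, which is (iii).
\end{proof}

\section{Isoperimetric inequality. Singular minimizers}
\label{sec:main}

In this last section we prove that $E$ is a minimizer when $L$ is large. The constant $M$ is now fixed, and until the last lines of the proof of Theorem~\ref{th:main} all constants are independent of $L$.

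Put $d=\theta(G)$, where $\theta$ is smooth, odd and nondecreasing, $|\theta|\leq1/2$, $\theta(\tau)=\tau$ for $|\tau|\leq1/4$, and $\theta$ is constant on $[1,\infty)$. We extend $d$ to an odd function on $\rrn$. It is negative exactly in $E$, and $|d|\leq C|z|$ for $|t|\leq L$. Let $\mathbb A$ be the $(n-7)$-dimensional subspace $\{x=y=0\}$. We begin with a subcalibration which gains from the drift.

\begin{lemma}
\label{lem:field}
For large $L$ there is a vector field $Z$, locally Lipschitz in $\rrn\setminus\mathbb A$, such that $|Z|\leq1$, $Z=N$ on $\Sg\setminus\mathbb A$, and
\begin{equation}
\label{eq:divZ}
\sgn(d)\,\divv_VZ\geq(|t|-C)\,|d|\qquad\text{almost everywhere}.
\end{equation}
Moreover, the last component of $Z$ satisfies $|Z_t|\leq|d|$ for $|t|\leq L$.
\end{lemma}

\begin{proof}
We work in $\{t>0\}$ and extend $Z$ to an even field. Observe that any $C^1$ field $Y$ with $|Y|\leq1$ and $Y=N$ on $\Sg$ satisfies $\escpr{D_NY,N}=0$ on $\Sg$. Hence $\divv_VY=H_V=0$ at the regular points of $\Sg$.

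\emph{Step 1. Near the singular set.} In $\cN_{1/4}$, writing $\chi_1$ for $\chi_1(|y|/\varphi_\eps)$, define
\[
Y'=\chi_1\,\frac{\hat y-(u/|y|)^{5/2}\nabla\tilde u}{\big(1+(u/|y|)^5|\nabla\tilde u|^2\big)^{1/2}}+(1-\chi_1)\,Z_\eps .
\]
Then $|Y'|\leq1$ and $Y'=N$ on $\Sg$. The functions
\[
(u-\varphi_\eps)/\rho,\qquad\nabla_x(u-\varphi_\eps),\qquad\nabla_wu,\qquad t\,\ptl_t\tilde u
\]
are bounded in $\cS^{-2}$, uniformly in $L$. On the support of $\chi_1$, the quantities $\rho$ and $\varrho$ are comparable. So the derivatives of order $m\leq2$ in $(\xi,s)$ of $Y'-Z_\eps$ and of $tY'_t$ are $O(\varrho^{1/2-m})$. By Proposition~\ref{prop:density}\,(i), the remainder
\[
R=\divv_VY'-a^{-1}\divv_{x,y}Z_\eps
\]
therefore satisfies $|R|\leq C\varrho^{-1/2}$. Where $|k-1|\leq\kappa$, it also satisfies $|\nabla_yR|\leq C\varrho^{-3/2}$.

If $\varrho$ is small, then $\Sg$ lies in $\{|k-1|<\kappa\}$ and $d=|y|-u$. In $\{|k-1|\leq\kappa\}$ we integrate the first inequality of Lemma~\ref{lem:subcal} along rays in $y$, starting from $\Sg$, where $\divv_VY'=0$. Elsewhere we use the second inequality and $|d|\leq C\varrho$. We find a small $r>0$, independent of $L$, such that
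\begin{equation}
\label{eq:hardy}
\sgn(d)\,\divv_VY'\geq c\,|d|/\varrho^2\qquad\text{in }\cN_{2r}.
\end{equation}

\emph{Step 2. Away from the singular set.} Let $Y''=\chi(|G|/g_1)\,\nabla G/|\nabla G|$, with $g_1$ so small that $Y''$ is smooth outside $\cN_{r/2}$. Put
\[
Y=\chi(\varrho/r)\,Y'+(1-\chi(\varrho/r))\,Y''.
\]
Again $|Y|\leq1$ and $Y=N$ on $\Sg$. Also $|Y_t|\leq C/L$, and $Y_t=0$ for $t\leq L$. We claim that
\begin{equation}
\label{eq:outer}
\sgn(d)\,\divv_VY\geq-C|d|\qquad\text{outside }\cN_r.
\end{equation}
Near $\Sg$, the fields $Y$ and $tY_t$ have uniformly bounded derivatives in $(\xi,s)$, and $G=x_1$, $V=V_0$ outside a fixed compact set. So $\divv_VY$ is uniformly Lipschitz in $\xi$ there. It vanishes on $\Sg$, and $|d|$ is comparable to the distance to $\Sg$ in the slice. Away from $\Sg$, the function $|d|$ is bounded below, the term $\chi(\varrho/r)\divv_VY'$ has the right sign by \eqref{eq:hardy}, and the other terms are bounded. This proves \eqref{eq:outer}.

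\emph{Step 3. Using the drift.} Define
\[
Z=(1-d^2)\,Y-\min(t,1)\,d\,T,\qquad T=\ptl_t-Y_tY.
\]
We have $|T|\leq1$ and $\escpr{T,Y}=Y_t(1-|Y|^2)$. Since $|d|\leq1/2$, and $|Y_t|\leq1/4$ for large $L$,
\[
|Z|^2\leq(1-d^2)^2|Y|^2+2|d||Y_t|\,(1-|Y|^2)+d^2\leq(1-d^2)^2+d^2\leq1.
\]
Clearly $Z=N$ on $\Sg$, and $|Z_t|\leq|d|$ for $t\leq L$. For $t\geq1$ we compute
\[
\divv_VZ=(1-d^2+dY_t)\divv_VY+d\,\big(\ptl_tV-2\escpr{\nabla d,Y}+\escpr{\nabla Y_t,Y}\big)-\escpr{\nabla d,T}.
\]
Let $\bar\varrho=\varrho$ in $\cN_r$ and $\bar\varrho=1$ elsewhere. We have $\ptl_tV=t+O(1)$, $|\nabla d|\leq C$ and $|\nabla Y_t|\leq C/\bar\varrho$. The function $\escpr{\nabla d,T}$ is bounded, and it vanishes on $\Sg$ because $T$ is tangent there. Where $|d|\leq c\bar\varrho$, its $\xi$-derivatives are $O(1/\bar\varrho)$. Hence it is $O(|d|/\bar\varrho)$ everywhere. The coefficient of $\divv_VY$ lies between $1/2$ and $2$. So \eqref{eq:divZ} follows from \eqref{eq:outer} outside $\cN_r$, and inside from \eqref{eq:hardy} and $c\varrho^{-2}-C\varrho^{-1}\geq-C'$. For $t\leq1$ the fields $Y$ and $T$ do not depend on $t$, and the factor $\min(t,1)$ only contributes terms $O(|d|)$.
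\end{proof}

Now we turn to the bulk of the measure. Let $\gamma$ denote the standard Gaussian probability measure on $\rrn$, and also its density. Let $P_\gamma$ be the associated perimeter, and $H=\{z<0\}$. We split unit normals as $(N_z,N')$.

\begin{lemma}
\label{lem:gauss}
If $|\gamma(F)-1/2|\leq1/4$ and $\int_Fz\,d\gamma\leq0$, then
\[
\int_{\ptl^*F}\big(N_z^2+\sigma^2|N'|^2\big)^{1/2}\gamma\,da\geq P_\gamma(H)+c\int_{F\triangle H}|z|\,d\gamma-C\big(\gamma(F)-\tfrac12\big)^2.
\]
\end{lemma}

\begin{proof}
Let $\mathbf b=(b_z,b')=\int_F(X,t)\,d\gamma=-\int_{\ptl^*F}N\gamma\,da$. Let $J$ be the Gaussian perimeter of a half-space of measure $\gamma(F)$, and let $J_0=P_\gamma(H)=(2\pi)^{-1/2}$. Then
\[
|\mathbf b|\leq J,\qquad0\leq J_0-J\leq C\big(\gamma(F)-\tfrac12\big)^2,\qquad\int_{F\triangle H}|z|\,d\gamma=J_0-|b_z|.
\]
The claim is trivial if $P_\gamma(F)\geq1$, so we assume the contrary. The main theorem of \cite{bbj} states that $P_\gamma(F)-J\geq c\,(J-|\mathbf b|)$, where $c$ is an absolute constant for $\gamma(F)\in[1/4,3/4]$. Moreover
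\[
(N_z^2+\sigma^2|N'|^2)^{1/2}\geq1+c|N'|^2,\qquad\int_{\ptl^*F}|N'|^2\gamma\,da\geq|b'|^2,
\]
the latter by the Cauchy--Schwarz inequality. So the left side of the claim is at least $J+c\,(J-|\mathbf b|+|b'|^2)$. If $|\mathbf b|\geq J/2$, then $|\mathbf b|-|b_z|\leq2|b'|^2/J$. Otherwise $J-|\mathbf b|\geq J/2$. In both cases we obtain the lower bound $J+c\,(J-|b_z|)$, and the lemma follows.
\end{proof}

We can now prove our main result.

\begin{theorem}
\label{th:main}
Let $n\geq8$ and $\sigma>1$, and let $S\subset\rr^{n-7}$ be compact. Then there are a smooth density $f=e^{-V}$ on $\rrn$, an open set $E$, a smooth embedding $\iota:\rr^{n-7}\to\{t>0\}$ and a constant $c>0$ such that:
\begin{itemize}
\item[(i)] $V$ is even, $\nabla^2V\geq c\,\mathrm{Id}$, and $V-V_0$ has compact support, as far from the origin as we wish.
\item[(ii)] $E$ has half of the total volume, and every set $F$ of the same volume satisfies
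\[
P(F)\geq P(E)+c\,\min\big\{\vol(F\triangle E),\,\vol(F^c\triangle E)\big\}^2.
\]
In particular, up to null sets, $E$ and its complement are the only minimizers of this volume.
\item[(iii)] The singular set of $\ptl E$ is $\iota(S)\cup-\iota(S)$. At each singular point the tangent cone is $\mathcal C\times\rr^{n-7}$.
\end{itemize}
\end{theorem}

\begin{proof}
Take $V$ and $E$ as in Section~\ref{sec:density}, with $L$ large. Statements (i) and (iii) follow from Proposition~\ref{prop:density}, and $E$ has half of the volume by symmetry. To prove (ii) we split the density as $f=\alpha f+\beta f$, where
\[
\beta(t)=\min\big\{1,\,e^{L(|t|-L)/4}\big\},\qquad\alpha=1-\beta.
\]
Denote the corresponding measures by $\mu_\alpha,\mu_\beta$ and the perimeters by $P_\alpha,P_\beta$. Note that
\begin{equation}
\label{eq:beta}
\beta\leq e^{-L^2/8}\ \text{ for }|t|\leq L/2,\qquad\int_\rr\beta\,e^{-t^2/2}\,dt\leq Ce^{-L^2/8}.
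\end{equation}
Let $F$ be a set of finite perimeter with $\vol(F)=\vol(E)$. Passing to the complement if necessary, we assume that $\int_Fz\,d\mu_\alpha\leq0$.

We first estimate $P_\beta$. By Lemma~\ref{lem:field}, for large $L$,
\[
\sgn(d)\,\frac{\divv(\beta fZ)}{\beta f}\geq\Big(|t|-\frac L4-C\Big)|d|\geq
\begin{cases}|d|,&|t|\geq L/2,\\-L|d|,&|t|<L/2.\end{cases}
\]
Take cutoffs $\eta_i\in C_0^\infty(\rrn\setminus\mathbb A)$, with values in $[0,1]$, such that $\eta_i\to1$ off $\mathbb A$ and $\int|\nabla\eta_i|f\to0$. They exist because $\mathbb A$ has codimension $8$ and $f$ is integrable. The divergence theorem gives
\[
\int(1_F-1_E)\,\divv(\eta_i\beta fZ)\,dv\leq P_\beta(F)-\int_\Sg\eta_i\beta f\,da.
\]
Since $1_F-1_E=\sgn(d)$ almost everywhere on $F\triangle E$, we obtain in the limit
\begin{equation}
\label{eq:tail}
P_\beta(F)-P_\beta(E)\geq\int_{(F\triangle E)\cap\{|t|\geq L/2\}}|d|\,d\mu_\beta-L\int_{(F\triangle E)\cap\{|t|<L/2\}}|d|\,d\mu_\beta.
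\end{equation}

Next we estimate $P_\alpha$. The measure $\mu_\alpha$ lives on $\{|t|<L\}$, where $V=V_0$ and $E=\{z<0\}$. Its total mass $m$ is bounded above and below. Since $\alpha$ is concave on $(-L,L)$, the probability measure proportional to $\alpha e^{-t^2/2}dt$ is the image of the standard Gaussian under an increasing $1$-Lipschitz $C^1$ diffeomorphism $\tau:\rr\to(-L,L)$. This is the one-dimensional case of Caffarelli's contraction theorem \cite{caffarelli}. Thus $\mu_\alpha/m$ is the image of $\gamma$ under the map which multiplies $z$ by $\sigma$ and applies $\tau$ to $t$.

Let $F'$ be the preimage of $F$ under this map. Then $P_\alpha(F)$ is at least $m/\sigma$ times the left side of Lemma~\ref{lem:gauss} for $F'$, while $P_\alpha(E)=(m/\sigma)P_\gamma(H)$. The volume constraint gives
\[
m\,\big|\gamma(F')-\tfrac12\big|=|\mu_\beta(F)-\mu_\beta(E)|\leq\mu_\beta(F\triangle E),
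\]
which is small by \eqref{eq:beta}. So Lemma~\ref{lem:gauss} applies, and
\begin{equation}
\label{eq:bulk}
P_\alpha(F)-P_\alpha(E)\geq c\int_{F\triangle E}|d|\,d\mu_\alpha-C\mu_\beta(F\triangle E)^2.
\end{equation}

It remains to absorb the negative terms. In each slice $\{t=\text{const}\}$, the set $\{|d|<\lambda\}$ has measure at most $C\lambda$ for the weight $e^{t^2/2}f$. Near the necks this follows by integrating first in $|y|$, and elsewhere from $|\nabla_\xi G|\geq c$ near $\Sg$. By \eqref{eq:beta} we get, for all $\lambda>0$,
\[
\mu_\beta(F\triangle E)\leq\frac1\lambda\int_{F\triangle E}|d|\,d\mu_\beta+C\lambda\,e^{-L^2/8}.
\]
Optimizing in $\lambda$, we deduce
\begin{equation}
\label{eq:mismatch}
\mu_\beta(F\triangle E)^2\leq Ce^{-L^2/8}\int_{F\triangle E}|d|\,d\mu_\beta.
\end{equation}
Now add \eqref{eq:tail} and \eqref{eq:bulk}. Use \eqref{eq:mismatch}, and the fact that $\mu_\beta\leq2e^{-L^2/8}\mu_\alpha$ on $\{|t|<L/2\}$. For large $L$ we conclude that
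\[
P(F)-P(E)\geq c\int_{F\triangle E}|d|\,f\,dv\geq c\,\vol(F\triangle E)^2,
\]
where the last step is proved like \eqref{eq:mismatch}.
\end{proof}

By choosing $S$ suitably we obtain the optimality of the regularity theorem.

\begin{corollary}
Let $n\geq8$ and $0\leq\lambda\leq n-7$. There is a smooth, even, uniformly log-concave density on $\rrn$ for which the singular set of every minimizer of half the total volume is nonempty and has Hausdorff dimension $\lambda$. For $\lambda=n-7$ the singular set can have positive $(n-7)$-dimensional measure.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{th:main} to a nonempty compact set of dimension $\lambda$, or to a closed ball.
\end{proof}

\begin{remark}
These boundaries are not Lipschitz graphs. Since the potentials are quadratic at infinity, \cite[Conjecture 2.4]{jerison} fails under any growth condition at infinity that admits the Gaussian densities $e^{-V_0}$.
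\end{remark}

\begin{remark}
The hypothesis $n\geq8$ enters because the Simons cone has to fit in a slice $\{t=\text{const}\}$. For $n\leq6$ all minimizers are smooth. So the only dimension in which the existence of singular minimizers for smooth log-concave densities is left open is that of $\rr^8$, where the singular set would be discrete.
\end{remark}

\end{document}
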